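# The thin-film equation with thermal noise: well-posedness, convergence of discretizations, and the rupture threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional thin-film equation with degenerate mobility $h^m$, driven by space-time white noise. We construct a global solution, unique in law, from every positive initial profile that is at least as regular as a Brownian path. We prove that the Grün–Rumpf discretization converges to it, and that for $m>2$ it satisfies the equation without counterterm or reflection term. The film ruptures almost surely if $m<7$, and almost surely never ruptures if $m\ge7$. All results include the physical case $m=3$. The main tool is an infinite-dimensional version of Nash's continuity argument.

## 1. Introduction

A viscous film subject to surface tension and thermal fluctuations is modelled [DMS, GMR] by
$$\partial_th+\partial_x\big(M(h)\,\partial_x^3h\big)=\partial_x\big(\sqrt{2M(h)}\,\xi\big),\qquad M(h)=h^m,\quad m>0,\tag{1}$$
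where $\xi$ is space-time white noise. The no-slip condition gives $m=3$. We work on $\mathbb T=\mathbb R/\mathbb Z$ and fix an arbitrary mean height $\bar h>0$; the temperature has been scaled out. Solutions have Brownian regularity in $x$, so the equation is singular as well as quasilinear and degenerate.

### 1.1 Previous results

For spatially regular noise, martingale solutions were constructed in [FG, GG] for $m=2$, and by Dareiotis, Gess, Gnann and Grün [DGGG] for $m\in[8/3,4)$. Later work treats data without full support [DGGS] and well-posedness with a repulsive potential [AS].

For white noise, Gvalani and Tempelmayr [GT] proved stochastic estimates for the renormalized model with non-degenerate mobility. Gess, Gvalani, Kunick and Otto [GGKO] introduced a reversible discretization based on the Grün–Rumpf mobility and proved that it stays positive for $m\ge3$. Their large-deviation heuristics suggested that, in the continuum, touch-down is excluded only for $m\ge8$.

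The strongest results are those of Gess, Otto and Sauerbrey [GOS], who work on an interval. They construct the diffusion associated with the Dirichlet form of (1), prove tightness of the discretization in equilibrium, and extend its positivity to $m\ge2$. In a simplified model, with mobility bounded above and below and no constraint $h\ge0$, they also prove convergence from equilibrium and characterize the limit as an energy solution. They point out two remaining obstacles:

* The diffusion is defined only outside an exceptional set of initial data, so it need not exist from any prescribed profile.
* Convergence for the true model requires the equality of weak and strong Sobolev spaces on a degenerate infinite-dimensional domain with boundary.

We remove both obstacles and settle the question of rupture.

### 1.2 Results

Let $X=\{h\in C(\mathbb T):\int h=\bar h\}$ and $U=\{h\in X:\min h>0\}$. Let $\gamma$ be the Gaussian measure on $X$ under which $\partial_xh$ is mean-zero white noise. The Gibbs measure is $\mu=\gamma(\cdot\,|U)$.

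Let $\mathcal C$ be the set of functions $F=f(\langle h,\varphi_1\rangle,\dots,\langle h,\varphi_k\rangle)$ with $f\in C_b^\infty$ and $\varphi_i$ smooth. Put $\nabla F=\sum_i\partial_if\,\varphi_i'$. The Dirichlet form of (1) is
$$\mathcal E(F)=\int_U\int_{\mathbb T}M(h)\,|\nabla F|^2\,dx\,d\gamma .$$
Its closure defines a diffusion (see [GOS] and Section 3). For a probability measure $\nu\ll\mu$, let $\mathbb Q_\nu$ be the law on $C([0,\infty);\overline U)$ of this diffusion started from $\nu$.

**Definition.** A *solution with initial datum $h_0$* is a law on $C([0,\infty);\overline U)$ under which the path starts at $h_0$ and the following holds for every $s>0$: the law $\nu_s$ of $h_s$ satisfies $\nu_s\ll\mu$, and $(h_{s+t})_{t\ge0}$ has law $\mathbb Q_{\nu_s}$.

Our class of initial data is
$$\mathcal X=\{h\in U:[h]<\infty\},\qquad [h]=\sup_{y\ne0}|y|^{-1/2}\|h(\cdot+y)-h\|_{L^4}.$$
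It contains $U\cap H^1$ and $U\cap C^{1/2}$, in particular the flat film. Also $\mu(\mathcal X)=1$, because Brownian paths lie in $B^{1/2}_{4,\infty}$ [CKR].

**Theorem A (well-posedness).** *Let $m>0$.*

1. *For every $h_0\in\mathcal X$ there is exactly one solution $\mathbb P_{h_0}$.*
2. *If $h^n\in\mathcal X$ converge uniformly to $h_0\in\mathcal X$ and $\sup_n[h^n]<\infty$, then $\mathbb P_{h^n}\to\mathbb P_{h_0}$ weakly. Moreover $\mathbb P_{h^n}(h_t\in S)\to\mathbb P_{h_0}(h_t\in S)$ for every $t>0$ and every Borel set $S$.*
3. *$\mathbb Q_\nu=\int\mathbb P_h\,\nu(dh)$ for all $\nu\ll\mu$. In particular $(\mathbb P_h)_{h\in\mathcal X}$ is a Markov family.*
4. *Under every $\mathbb P_{h_0}$, the law of $h_t$ tends to $\mu$ in total variation as $t\to\infty$.*

To describe the discretization, let $X_N\subset X$ consist of the functions that are linear on each cell $[i/N,(i+1)/N]$, with nodal values $h_i$. Let $\gamma_N\propto\exp(-\frac12\int|\partial_xh|^2)\,dh$ on $X_N$. Fix a smooth function $\hat M$ on $(0,\infty)^2$ such that $\hat M(p,q)$ lies between $M(p)$ and $M(q)$. On the $i$-th cell set
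$$a_N(h)=\hat M(h_i,h_{i+1}),\qquad \nabla_NF=N^2\big(\partial_{h_{i+1}}F-\partial_{h_i}F\big).$$
The *scheme* is the diffusion associated with the closure of
$$\mathcal E_N(F)=\int_{U\cap X_N}\int_{\mathbb T} a_N(h)\,|\nabla_NF|^2\,dx\,d\gamma_N,\qquad F\in\mathcal C .$$
In $U\cap X_N$ it solves an SDE with smooth, locally elliptic coefficients. It can therefore start at any point of this set, and then has absolutely continuous marginals. The Grün–Rumpf choice $\hat M(p,q)^{-1}=\int_0^1M(p+s(q-p))^{-1}ds$ gives the scheme of [GGKO].

**Theorem B (convergence).** *Let $h^N_0\in U\cap X_N$ be bounded in $H^1$ and converge uniformly to $h_0\in U$. For every $m>0$ and every $\hat M$, the scheme started at $h_0^N$ converges in law to $\mathbb P_{h_0}$ in $C([0,\infty);C(\mathbb T))$. The stationary scheme converges to $\mathbb Q_\mu$.*

**Theorem C (rupture).** *Let $h_0\in\mathcal X$. If $m<7$, then $\mathbb P_{h_0}$-almost surely there are arbitrarily large times $t$ with $\min h_t=0$. If $m\ge7$, then $\mathbb P_{h_0}$-almost surely $\min h_t>0$ for all $t$.*

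Thus a no-slip film ruptures almost surely, although each of its Grün–Rumpf approximations stays positive forever. For comparison, the deterministic equation preserves positivity for $m\ge7/2$ [BBD].

Fix an even smooth probability density $\rho$ supported in $[-1,1]$. Write $\rho_\varepsilon=\varepsilon^{-1}\rho(\cdot/\varepsilon)$ and $h^\varepsilon=\rho_\varepsilon*h$.

**Theorem D (the equation).** *Let $m>2$ and $h_0\in\mathcal X$. On an extension of the probability space of $\mathbb P_{h_0}$ there is a cylindrical Wiener process $W$ on $L^2(\mathbb T)$ such that, for smooth $\varphi$ and $0<s<t$,*
$$\langle h_t-h_s,\varphi\rangle=\lim_{\varepsilon\to0}\int_s^t\langle M(h_r^\varepsilon)\,\partial_x^3h_r^\varepsilon,\varphi'\rangle\,dr-\int_s^t\langle\sqrt{2M(h_r)}\,\varphi',dW_r\rangle ,$$
*where the limit is in probability.*

The drift is interpreted as for the energy solutions of [GJ]. Uniqueness in this paper means uniqueness in law within the class of the Definition. We make no claim about pathwise uniqueness or about initial data with dry regions.

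### 1.3 The main idea

We compare the law of $h_t$ with the Gaussian law $\gamma_t$ obtained by freezing the mobility at $M(h_0)$. Put $\ell=t^{1/4}$. At time $t$ the mobility has changed by about $\ell^{1/2}$, while $\nabla\log(d\gamma_t/d\gamma)$ has size $\ell^{-5/2}$. Relative entropy is therefore produced at rate $\ell\cdot\ell^{-5}=1/t$. The logarithmic Sobolev inequality for $\gamma_t$ damps it at the same rate. So it stays bounded as $t\to0$, although the number of active modes diverges.

Nash's logarithmic estimate [N] then shows that any two solutions overlap by a fixed amount at small times, and this forces uniqueness. The first step is a form of Yau's relative entropy method [Y].

## 2. Notation and standard tools

Write $\partial=\partial_x$, $\|\cdot\|_p$ for the norm of $L^p(\mathbb T)$, and $\|\cdot\|=\|\cdot\|_2$. We allow $N=\infty$, with $X_\infty=X$, $\gamma_\infty=\gamma$ and $a_\infty(h)=M(h)$.

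Let $\mathcal H_N\subset L^2$ be the space of mean-zero functions that are constant on cells; $\mathcal H_\infty$ consists of all mean-zero functions. Let $Jv$ be the mean-zero primitive of $v$. Then $\gamma_N$ is the law of $\bar h+J\zeta$, where $\zeta$ is a standard (cylindrical) Gaussian in $\mathcal H_N$.

Let $D$ be the gradient with respect to the variable $\partial h\in\mathcal H_N$. Let $B=B_N$ be minus the second difference quotient, with $B_\infty=-\partial^2$. Summation by parts gives
$$\nabla_N=B_ND .$$
We often drop the index $N$. Uniformly in $N$, the eigenvalue of $B$ at frequency $0<|k|\le N/2$ is comparable to $k^2$, and $\|Jv\|\asymp\|B^{-1/2}v\|$. For $F=\langle h,\varphi\rangle$ we have $\|\nabla_NF\|\le\|\varphi'\|$, and $\nabla_NF\to\varphi'$ uniformly.

**Gaussian analysis** [Bo]. The Malliavin–Sobolev space $D^{1,2}(\gamma)$ contains the Lipschitz functions on $X$, and these have bounded $D$. Its elements obey the chain rule, satisfy $DF=0$ a.e. on level sets, and are absolutely continuous on almost every line in a given smooth direction. Translation by a smooth mean-zero function changes $\gamma$ by a density that is bounded on bounded sets.

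Put $\mathbb D=\{F\in D^{1,2}:\nabla F=BDF\in L^2(\gamma;L^2)\}$. Let $\Pi_n$ be the projection on frequencies $|k|\le n$ and $\mathcal F_n=\sigma(\Pi_nh)$. Then
$$\nabla\,\mathbb E[F|\mathcal F_n]=\Pi_n\mathbb E[\nabla F|\mathcal F_n],\tag{2}$$
so $\mathcal C$ is dense in $\mathbb D$.

**Entropy.** The relative entropy satisfies
$$\int G\,d\nu\le\operatorname{Ent}(\nu|\sigma)+\log\int e^Gd\sigma,\qquad \nu(S)\le\frac{\operatorname{Ent}(\nu|\sigma)+\log2}{\log(1/\sigma(S))}.\tag{3}$$
If $\sigma$ is Gaussian and $R$ is $L$-Lipschitz in the Cameron–Martin norm, then (3) and Gaussian concentration give
$$\int R^2d\nu\le2\int R^2d\sigma+CL^2\big(1+\operatorname{Ent}(\nu|\sigma)\big).\tag{4}$$

**Dirichlet forms** [MR, CF]. A conservative, strongly local, quasi-regular Dirichlet form has an associated reversible diffusion. A closed set has capacity zero if and only if the stationary diffusion almost surely never hits it. The diffusion killed on entering an open set $O$ is determined by the restriction of the form to functions vanishing a.e. on $O$. We write $\mathcal E_1=\mathcal E+\|\cdot\|^2_{L^2}$.

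All forms below are of the type $\iint a(h)|\nabla F|^2$. They have $a\le C(1+\|h\|_\infty^m)$ and an invariant probability measure bounded by $C\gamma_N$. Consider the stationary process and $F=\langle h,\varphi\rangle$. The Lyons–Zheng decomposition writes $F(h_t)-F(h_s)$ as half the sum of a forward and a backward martingale increment, each with bracket $2\int_s^t\int a|\nabla F|^2$. Take for $\varphi$ a mollifier at scale $|t-s|^{1/4}\le1$, and use $\operatorname{Var}_{\gamma_N}(h(x)-h(y))\le|x-y|$. This gives, uniformly in $N$ (as in [GOS]),
$$\big(\mathbb E|h_t(x)-h_s(y)|^p\big)^{1/p}\le C_p\big(|t-s|^{1/8}+|x-y|^{1/2}\big).\tag{5}$$
If $a$ is bounded, one can take $C_p=C\sqrt p$. The Garsia–Rodemich–Rumsey inequality then gives
$$\mathbb E\exp\big(c\|h\|^2_{C^\beta([0,1];C(\mathbb T))}\big)\le C\qquad(\beta<1/8).\tag{6}$$

## 3. The boundary of configuration space

### 3.1 Entropic repulsion and cutoff functions

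**Lemma 1.** *Let $I$ be an interval of length at most $1/4$, possibly a point. Let $O$ be the oscillation of a Brownian motion over time $|I|$. For $s>0$ and $\Psi\ge0$,*
$$\int_U\Psi(\operatorname{osc}_Ih)\,\mathbf 1_{\{\min_Ih\le s\}}\,d\gamma\le Cs\,\mathbb E\big[(s+O)^2\Psi(O)\big].$$
*Moreover $\gamma(\partial U)=0$, and*
$$\gamma(U\cap\{h(x)\le s\})\le Cs^3,\qquad\gamma(0<\min h\le s)\le Cs.\tag{7}$$

*Proof.* Let $I'$ be the interval of length $1/2$ concentric with $I$. Write $h=\bar h+b-\int b$, where $b$ is a Brownian bridge starting at the left end of $I'$. The law of $b|_{I'}$ has a bounded density with respect to Wiener measure. Given $b|_{I'}$, the variable $\int b$ is Gaussian with a fixed positive variance. So the law of $h|_{I'}$ has a bounded density with respect to Brownian motion with Lebesgue-distributed starting point.

Under the latter measure, $\min_Ih$ is Lebesgue-distributed given the increments. This gives the factor $s$, and also $\gamma(\partial U)=0$. The two pieces of $h$ on $I'\setminus I$ are independent Brownian motions, run for time at least $1/8$ from height at most $s+O$. Each stays positive with probability at most $C(s+O)$.

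For (7), take $I=\{x\}$, or cover $\mathbb T$ by intervals of length $s^2$. ∎

The function $\min h$ is too rough to serve as a cutoff in $\mathbb D$, so we regularize it.

**Lemma 2.** *Let $0<\eta\le1/5$.*

*(a) There is a function $\omega_\eta$ on $X$ with $\min h\le\omega_\eta\le\min h+\eta$ and the following property. If $\theta$ is smooth and $\theta'$ has compact support, then $G=\theta(\omega_\eta/\eta)\in\mathbb D$ and $\|\nabla G\|_{L^4(\gamma;L^2)}\le C_\theta\eta^{-5}$.*

*(b) Fix a monotone $\theta$ equal to $1$ on $(-\infty,2]$ and $0$ on $[3,\infty)$, and put $e_\eta=\theta(\omega_\eta/\eta)$. Then $e_\eta=1$ if $\min h\le\eta$, $e_\eta=0$ if $\min h\ge3\eta$, and*
$$\mathcal E(e_\eta)\le C\eta^{m-7}.$$
*For a.e. $h$, the function $\nabla e_\eta$ is zero or is supported in an interval of length at most $2\eta^2$ containing a point where $h\le3\eta$.*

*(c) There are $z_R\in\mathbb D$ with $0\le z_R\le1$, each equal to $1$ outside a compact subset of $X$, such that $z_R\to0$ and $\|\nabla z_R\|\to0$ in $L^4(\gamma)$ as $R\to\infty$.*

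*Proof.* (a) Let $r_j=\eta^22^{-j}$, and let $\Lambda_j\subset\mathbb T$ consist of $\lceil1/r_j\rceil$ equally spaced points. Set
$$\omega_\eta(h)=\inf_{j\ge0,\ x\in\Lambda_j}\big\{\rho_{r_j}*h(x)+\eta(1-2^{-j/4})\big\}.$$
The bounds on $\omega_\eta$ are clear. Suppose that the minimum over $j\le n$ is attained at $(j,x)$ with $j\ge1$. Comparison with the nearest point of $\Lambda_{j-1}$ gives
$$\operatorname{osc}_{I_{j,x}}h\ge c\eta2^{-j/4}=c2^{j/4}\sqrt{r_j},\qquad I_{j,x}=[x-3r_j,x+3r_j].\tag{8}$$
This event has $\gamma$-measure at most $C\exp(-c2^{j/2})$. By Borel–Cantelli, the truncated minima almost surely equal $\omega_\eta$ for large $n$.

Where $(j,x)$ attains the minimum, the gradient of the truncated version of $G$ is $\eta^{-1}\theta'\,\rho_{r_j}'(\cdot-x)$. Its norm is at most $C\eta^{-1}r_j^{-3/2}$. Summing over $(j,x)$ shows that these gradients are dominated by a function of $L^4$ norm at most $C\eta^{-5}$. They therefore converge. This proves (a) and the last statement of (b).

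(b) If $(j,x)$ attains the infimum and $\theta'\neq0$, then $\min_{I_{j,x}}h\le3\eta$. Hence $M(h)\le(3\eta+\operatorname{osc}_{I_{j,x}}h)^m$ on $I_{j,x}$. Lemma 1 and (8) give
$$\mathcal E(e_\eta)\le C\sum_{j\ge0}r_j^{-1}\cdot\eta^{-2}r_j^{-3}\cdot\eta^{m+3}e^{-c2^{j/2}}\le C\eta^{m-7}.$$

(c) Put $k_0=\rho_1$ and $k_j=\rho_{2^{-j}}-\rho_{2^{1-j}}$. Let $Z=\sup_{j,x}2^{j/4}|k_j*h(x)|$ and $z_R=1\wedge(Z-R)^+$. The sublevel sets of $Z$ are compact by Arzelà–Ascoli.

The terms of level $j$ have gradients of norm at most $C2^{7j/4}$. One of them can exceed $R$ only if $\|h\|_{C^{1/3}}\ge cR2^{j/12}$, which has probability at most $C\exp(-cR^22^{j/6})$. Approximate $Z$ by maxima over finite sets, sum over $j$, and pass to the weak limit. ∎

### 3.2 Weak and strong Sobolev spaces coincide

Let $U_n=\{h\in X:1/n<h<n\}$. Call $\chi$ a *test function* if it is Lipschitz on $X$ and vanishes outside some $U_n$. If $\chi F\in D^{1,2}$ for all test functions $\chi$, then $DF$ is defined a.e. on $U$ by locality.

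Let $\mathcal D$ be the space of such $F\in L^2(U,\gamma)$ for which $DF\in H^2(\mathbb T)$ a.e. and $\mathcal E(F)<\infty$, where $\nabla F=BDF$. Since $M$ is bounded below on each $U_n$, this space is complete under $\mathcal E_1$.

**Proposition 3.** *$\mathcal C$ is dense in $\mathcal D$.*

*Proof.* Let $\mathcal D_0$ be the closure of $\mathcal C$. By weak compactness, it contains the $L^2$-limit of any of its sequences of bounded energy.

*Step 1. If $G\in\mathbb D$ is bounded and vanishes for $\|h\|_\infty>R$, then $G|_U\in\mathcal D_0$.* Let $G_n=\mathbb E[G|\mathcal F_n]$. By (2) and Cauchy–Schwarz,
$$\|\nabla G_n\|^2\le\gamma(\|h\|_\infty\le R\,|\mathcal F_n)\ \mathbb E\big[\|\nabla G\|^2\big|\mathcal F_n\big].$$
The remainder $h-\Pi_nh$ is independent of $\mathcal F_n$, and the moments of its sup norm are bounded uniformly in $n$. Markov's inequality therefore gives
$$\gamma(\|h\|_\infty\le R\,|\mathcal F_n)\ \mathbb E\big[1+\|h\|_\infty^m\big|\mathcal F_n\big]\le C_R.$$
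So $\int(1+\|h\|_\infty^m)\|\nabla G_n\|^2d\gamma$ is bounded in $n$. Each $G_n$ lies in $\mathcal D_0$, by cutoff and mollification in finitely many variables. The claim follows.

*Step 2. Localization.* Let $F\in\mathcal D$. By truncation we may assume that $F$ is bounded. Then $(1-z_R)F\to F$ in $\mathcal D$, so we may assume that $F$ vanishes outside a compact set $\mathcal K$.

The open sets $\{h>\bar h/2\text{ on }I\}$, with $I$ a nondegenerate closed interval, cover $X$. Since $\mathcal C$ separates points, there is a subordinate partition of unity on $\mathcal K$ with elements in $\mathcal C$. So we may also assume that $F(h)=0$ unless $h>\bar h/2$ on a fixed $I$. Extend $F$ by zero outside $U$.

*Step 3. Translation.* We adapt the classical argument for domains with the segment property. Choose a smooth mean-zero $\varphi$ with $\varphi=1$ outside $I$, and let $F_\varepsilon(h)=F(h+\varepsilon\varphi)$. If $\min h>-\varepsilon/2$ and $F_\varepsilon(h)\ne0$, then $h+\varepsilon\varphi\in U_n$ for some $n=n(\varepsilon)$.

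Lemma 2(a) provides a bounded $\chi_\varepsilon\in\mathbb D$ equal to $1$ on $U$ and to $0$ on $\{\min h\le-\varepsilon/2\}$. Let $\chi$ be a test function equal to $1$ on $U_n$. Then
$$G=\chi_\varepsilon F_\varepsilon=\chi_\varepsilon\cdot(\chi F)(\cdot+\varepsilon\varphi)\in D^{1,2}.$$
By locality, $\nabla G=\chi_\varepsilon(\nabla F)(\cdot+\varepsilon\varphi)+F_\varepsilon\nabla\chi_\varepsilon$. This is square integrable, because $M$ is bounded below on $U_n$. Step 1 gives $F_\varepsilon|_U\in\mathcal D_0$.

If $\varepsilon$ is small, $h\in U$ and $F_\varepsilon(h)\ne0$, then $h\le2(h+\varepsilon\varphi)$ on $\mathbb T$. Hence $M(h)\le2^mM(h+\varepsilon\varphi)$, and $\mathcal E(F_\varepsilon)\le C\mathcal E(F)$ uniformly in $\varepsilon$. Since $F_\varepsilon\to F$ in $L^2$, we get $F\in\mathcal D_0$. ∎

So $(\mathcal E,\mathcal D)$ is the closure of $(\mathcal E,\mathcal C)$. It is conservative and strongly local. It is quasi-regular on $\overline U$, because $\mathcal C$ is dense and separates points, and Lemma 2(c) provides a compact nest. This defines the laws $\mathbb Q_\nu$ and a semigroup $P_t$.

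The Gaussian measure conditioned on the convex set $U_n$ satisfies the Poincaré inequality $\operatorname{Var}F\le\mathbb E\|DF\|^2$ for $F\in\mathcal C$ [FU]. By density it holds for $F\in\mathcal D$. So $\mathcal E(F)=0$ only for constant $F$. The spectral theorem now gives
$$P_tf\to\textstyle\int f\,d\mu\quad\text{in }L^1(\mu)\text{ as }t\to\infty.\tag{9}$$
In particular $\mathbb Q_\mu$ is ergodic.

### 3.3 The capacity of the boundary

**Proposition 4.** *The set $\partial U=\{\min h=0\}$ has capacity zero if and only if $m\ge7$.*

*Proof.* Let $m\ge7$. As $\eta\to0$, the functions $e_\eta$ have bounded energy and tend to $0$ in $L^2(U)$. By Mazur's lemma, some convex combinations of them tend to $0$ in $\mathcal D$. Each combination equals $1$ near $\partial U$, so the capacity is zero.

Let $m<7$, and suppose that the capacity is zero. Then there are $F_n\in\mathcal D$, each equal to $1$ a.e. near $\partial U$, with $\sum_n\mathcal E_1(F_n)<\infty$.

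Fix a closed interval $I$ of length $1/2$ and a smooth mean-zero $\varphi$ with $\varphi=1$ outside $I$. Let $\Phi=J\varphi$ and $r_0=\bar h/(8\|\varphi\|_\infty)$. The set of $h\in U$ with $\min h<r_0$ and $h>\bar h/2$ on $I$ is open and nonempty, so it has positive measure. For such $h$ put
$$h^{(r)}=h+(r-\min h)\varphi,\qquad0\le r\le r_0.$$
Then $h^{(r)}=r+h-\min h$ outside $I$, and $h^{(r)}\ge\bar h/4$ on $I$. In particular $\min h^{(r)}=r$.

Let $x_*$ be the point where $h$ is minimal. By Vervaat's theorem [V], under $\gamma$ the path $h(x_*+\cdot)-\min h$ is a Brownian excursion, that is, a three-dimensional Bessel bridge. By the Dvoretzky–Erdős test [DE], for each $\kappa>1/2$ and a.e. $h$ there is $c>0$ with $h(x_*+y)-\min h\ge c|y|^\kappa$ for $|y|\le1/2$. Choose $\kappa>1/2$ with $\kappa(m-1)<3$. Then
$$\mathcal R(h):=\int_0^{r_0}\!\!\int_{\mathbb T}\frac{|\Phi-\Phi(x_*)|^2}{M(h^{(r)})}\,dx\,dr\le C+C\int_0^1\!\!\int_0^{r_0}\frac{y^2}{(r+cy^\kappa)^m}\,dr\,dy<\infty .$$

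Disintegrate $\gamma$ along the lines $h+\mathbb R\varphi$. For a.e. $h$ as above,
$$\epsilon_n:=\int_0^{r_0}\Big(F_n^2+\int M|\nabla F_n|^2dx\Big)(h^{(r)})\,dr\to0 .$$
Also $r\mapsto F_n(h^{(r)})$ has an absolutely continuous version equal to $1$ for small $r$. Since $\nabla F_n$ has mean zero, its derivative is
$$\langle DF_n,\varphi'\rangle=-\langle\nabla F_n,\Phi-\Phi(x_*)\rangle .$$
Cauchy–Schwarz gives $\sup_r|F_n(h^{(r)})-1|^2\le\epsilon_n\mathcal R(h)\to0$. This contradicts $\int_0^{r_0}F_n(h^{(r)})^2dr\to0$. ∎

## 4. Convergence of the discrete semigroups

Let $I_Nh$ be the nodal interpolant of $h$. Put $c_N(h)=\int(I_Nh-h)$ and $\pi_Nh=I_Nh-c_N(h)$, and let $\pi_\infty$ be the identity. In the variable $\partial h$, the map $\pi_N$ is the orthogonal projection on $\mathcal H_N$. So it maps $\gamma$ to $\gamma_N$. For each $h$ we have $\pi_Nh\to h$ uniformly.

We identify a function on $X_N$ with its composition with $\pi_N$, and extend functions on $U\cap X_N$ by zero. The semigroup $P^N_t$ of the scheme then defines self-adjoint contractions $T^N_tF=P^N_t\mathbb E[F|\pi_N]$ on $L^2(\gamma)$. Likewise $T_t^\infty F=\mathbf 1_UP_t(F|_U)$.

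**Proposition 5.** *$T_t^N\to T^\infty_t$ strongly for every $t>0$.*

*Proof.* Let $R^N=\int_0^\infty e^{-t}T^N_tdt$. Then $T_t^N$ is the continuous function $r\mapsto e^{t-t/r}$ of $R^N$, with value $0$ at $r=0$. So it suffices to prove $R^NF\to R^\infty F$ for bounded $F$.

Put $u_N=R^NF$ and $\Xi_N=\sqrt{a_N}\,\nabla_Nu_N$. Then $|u_N|\le\sup|F|$ and
$$\int\big(u_N^2+\|\Xi_N\|^2\big)\,d\gamma=\int Fu_N\,d\gamma.\tag{10}$$
Let $(u,\Xi)$ be a weak limit point. It vanishes outside $U$, because $\gamma(\partial U)=0$.

Let $\chi$ be a test function vanishing outside $U_n$. Put $\chi_N=\chi\,\theta(4nc_N)$, where $\theta\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. Then $\chi_N\to\chi$ and $D\chi_N\to D\chi$ boundedly a.e., and $1/(2n)\le\pi_Nh\le2n$ where $\chi_N\neq0$. Therefore $\chi_Nu_N$ is bounded in $D^{1,2}$, with
$$D(\chi_Nu_N)=u_ND\chi_N+\chi_NB_N^{-1}\big(a_N^{-1/2}\Xi_N\big).$$
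Extended by zero on $\mathcal H_N^\perp$, the operators $B_N^{-1}$ converge strongly to $B_\infty^{-1}$. Also $a_N(\pi_Nh)\to M(h)$ uniformly in $x$ for $h\in U$. Passing to the limit shows that $u\in\mathcal D$ and $\Xi=\sqrt M\,\nabla u$.

For $G\in\mathcal C$, dominated convergence gives $\sqrt{a_N}\,\nabla_NG\to\mathbf 1_U\sqrt M\,\nabla G$ in $L^2(\gamma;L^2)$. The weak equation for $u_N$ thus yields $\mathcal E_1(u,G)=\int_UFG\,d\gamma$. By Proposition 3 this holds for all $G\in\mathcal D$, so $u=R^\infty F$. Finally, (10) and the same identity for $u$ show that the norms converge. So the convergence is strong. ∎

**Corollary 6.** *Let $N_n\to\infty$, with $N_n=\infty$ allowed. Let $f_n$ be probability densities with respect to $\gamma_{N_n}$, carried by $U$, with $f_n\to f$ weakly in $L^1(\gamma)$. Then the diffusions started from $f_n\gamma_{N_n}$ converge in law to $\mathbb Q_{f\gamma}$.*

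*Proof.* The $f_n$ are uniformly integrable, so tightness follows from (5). For bounded continuous $F_i$, the expectation of $\prod_iF_i(h_{t_i})$ is
$$\int f_n\,T^{N_n}_{t_1}\big(F_1\,T^{N_n}_{t_2-t_1}(F_2\cdots)\big)\,d\gamma .$$
The factor multiplying $f_n$ is bounded, and it converges in measure by Proposition 5. ∎

## 5. Comparison with a Gaussian process

Fix $K\ge1$, $N\le\infty$ and $h_0\in X_N$ with $1/K\le h_0\le K$. Assume $\|\partial h_0\|\le K$ if $N<\infty$, and $[h_0]\le K$ if $N=\infty$. We call such data *$K$-admissible*. Constants in this section depend only on $K$, $m$ and $\hat M$.

### 5.1 The localized and frozen dynamics

Let $\delta\le1/(2K)$ be small. It is fixed in Lemma 9, and until then constants do not depend on it. Choose a smooth $\vartheta$ with compactly supported derivative such that $\vartheta(y)=y$ for $|y|\le\delta/2$ and $|\vartheta(y)|\le\min(|y|,\delta)$. Set
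$$a_0=a_N(h_0),\qquad\tilde a(h)=a_N\big(h_0+\vartheta(h-h_0)\big),$$
where $\vartheta$ acts on nodal values if $N<\infty$.

For a piecewise linear $k$, let $k^\sharp$ be the maximum of $|k|$ on each cell. For $N=\infty$ let $k^\sharp=|k|$. Then $\|k^\sharp\|_p\le C\|k\|_p$, $|k_1^\sharp-k_2^\sharp|\le(k_1-k_2)^\sharp$, and
$$|\tilde a(h)-a_0|\le C\min\big((h-h_0)^\sharp,\delta\big).\tag{11}$$

The *localized* diffusion, with semigroup $\tilde P_t$, is associated with the form $\int_{X_N}\int\tilde a|\nabla F|^2dx\,d\gamma_N$ on $\mathbb D$. This form is quasi-regular by Lemma 2(c).

Let $\tau$ be the exit time from the ball $\mathcal B=\{\|h-h_0\|_\infty\le\delta/4\}$. *The localized and the true diffusion agree when killed at $\tau$.* For $N<\infty$ they solve the same SDE near $\mathcal B$. For $N=\infty$, the elements of $\mathcal D$ and of $\mathbb D$ that vanish outside $\mathcal B$ are the same, and the two forms agree on them.

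The *frozen* diffusion has mobility $a_0$. It is an Ornstein–Uhlenbeck process. Let $A=Ba_0B$ be the self-adjoint operator on $\mathcal H_N$ with form $\int a_0|Bv|^2$, and put
$$S_th=\bar h+Je^{-tA}\partial h,\qquad\Gamma_t=1-e^{-2tA}.$$
The transition probability $\gamma_t^h$ of the frozen diffusion is the law of $S_th+J\Gamma_t^{1/2}\zeta$. We abbreviate $\gamma_t=\gamma_t^{h_0}$.

The density $g=g_t^h=d\gamma_t^h/d\gamma_N$ lies in every $L^p(\gamma_N)$ with $p<\infty$. Its logarithm is a continuous quadratic polynomial on $X_N$. At the point $S_th+J\Gamma_t^{1/2}\zeta$,
$$\log g=-\tfrac12\log\det\Gamma_t+\tfrac12\|\partial S_th\|^2+\langle\Gamma_t^{1/2}\partial S_th,\zeta\rangle-\tfrac12\|e^{-tA}\zeta\|^2,\tag{12}$$
$$D\log g=\partial S_th-e^{-2tA}\Gamma_t^{-1/2}\zeta.\tag{13}$$
Since $\Gamma_t\le2tA$, the Gaussian logarithmic Sobolev and Poincaré inequalities give
$$\operatorname{Ent}(u\gamma_t^h|\gamma_t^h)\le t\int\frac{\|A^{1/2}Du\|^2}u\,d\gamma_t^h,\qquad\operatorname{Var}_{\gamma^h_t}v\le2t\int\|A^{1/2}Dv\|^2d\gamma_t^h.\tag{14}$$
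On bounded sets, $\log g$ and $D\log g$ are bounded. Using Lipschitz cutoffs, (14) therefore applies to probability densities $u$ and bounded functions $v$ that belong to $D^{1,2}(\gamma_N)$ locally on bounded sets.

**Lemma 7.** *Let $t=\ell^4\le1$.*

*(a) The operators $\Theta_1=\ell^{-1/2}J\Gamma_t^{1/2}$ and $\Theta_2=\ell^{5/2}Be^{-2tA}\Gamma_t^{-1/2}$ have norm at most $C\ell^{1/2}$ from $\mathcal H_N$ to $L^2$, and at most $C$ from $\mathcal H_N$ to $L^\infty$.*

*(b) The function $k=S_th-S_th_0$ satisfies $\|k\|+\ell\|\partial k\|+\ell^3\|B\partial k\|\le C\|h-h_0\|$.*

*(c) We have*
$$\|S_th_0-h_0\|_4\le C\ell^{1/2},\qquad\|S_th_0-h_0\|_\infty\le C\ell^{1/4},$$
$$\|\partial S_th_0\|\le C\ell^{-1/2},\qquad\|B\partial S_th_0\|_4\le C\ell^{-5/2}.$$

*(d) $-\log\det\Gamma_t\le C/\ell$.*

*Proof.* As forms, $A\asymp B^2$. So the $j$-th eigenvalue of $A$ is comparable to $j^4$, which gives (d). By operator monotonicity,
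$$\|Jv\|\asymp\|A^{-1/4}v\|,\qquad\|Bv\|\asymp\|A^{1/2}v\|.$$
We also have
$$\|Jv\|_\infty^2\le2\|Jv\|\,\|v\|,\qquad\|Bv\|_\infty\le C\big(\ell^{-1/2}\|A^{1/2}v\|+\ell^{3/2}\|Av\|\big).$$
The last bound is the Fourier estimate $\|q\|_\infty\le C(\ell^{-1/2}\|q\|+\ell^{3/2}\|Bq\|)$, applied to $q=a_0Bv$.

The spectral theorem now gives (a) and (b). If $\|\partial h_0\|\le K$, it also gives $\|S_th_0-h_0\|_\infty\le C\ell^{1/2}$, $\|\partial S_th_0\|\le K$ and $\|B\partial S_th_0\|_\infty\le C\ell^{-5/2}$. This proves (c) for $N<\infty$.

For $N=\infty$, write $S_th_0=\bar h+\partial q_t$, where $\dot q=-a_0\partial^4q$ and $q_0=J(h_0-\bar h)$. The coefficient $a_0$ is bounded below, and bounded in $C^{1/4}$ because $B^{1/2}_{4,\infty}\subset C^{1/4}$. So $-a_0\partial^4$, with domain $W^{4,4}$, generates an analytic semigroup on $L^4$, with uniform constants [L, Chapter 3]. The datum $q_0$ is bounded in $B^{3/2}_{4,\infty}=(L^4,W^{4,4})_{3/8,\infty}$. By [L, Chapter 2],
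$$\|\dot q_t\|_4+t\|\dot q_t\|_{W^{4,4}}\le Ct^{-5/8}.$$
Since $\partial^4q=-\dot q/a_0$, the fourth bound in (c) follows. Interpolation gives
$$\|\partial\dot q_t\|_4\le Ct^{-7/8},\qquad\|\partial\dot q_t\|_\infty\le Ct^{-15/16},\qquad\|\partial^2\dot q_t\|_4\le Ct^{-9/8}.$$
Integrating the first two over $(0,t)$ and the third over $(t,1)$ gives the other bounds. ∎

### 5.2 The entropy estimate

**Lemma 8.** *For $h\in X_N$ and $t\le1$ there is a function $R_t$ on $X_N$ which is $C\delta$-Lipschitz in the Cameron–Martin norm of $\gamma_t^h$ and satisfies*
$$\int R_t^2\,d\gamma_t^h\le C\big(1+t^{-1/2}\|h-h_0\|^2\big),\tag{15}$$
*such that the following holds for small $\delta$.*

*Let $s>0$, let $f_s\in L^2(\gamma_N)$ be a probability density, and put $f_t=\tilde P_{t-s}f_s$ and $u_t=f_t/g_t^h$. Let $\theta\ge0$ be lower semicontinuous on $(0,\infty)$, set $\theta(0)=0$, and let $\Phi(u)=\int_1^u(u-y)\theta(y)\,dy$. Then for $s\le t_1<t_2\le1$,*
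$$\begin{aligned}\int\Phi(u_{t_2})\,d\gamma^h_{t_2}&+\frac78\int_{t_1}^{t_2}\!\!\int\theta(u_t)\|A^{1/2}Du_t\|^2\,d\gamma_t^h\,dt\\&\le\int\Phi(u_{t_1})\,d\gamma^h_{t_1}+C\int_{t_1}^{t_2}\!\!\int u_t^2\,\theta(u_t)R_t^2\,d\gamma_t^h\,\frac{dt}t.\end{aligned}\tag{16}$$

*Proof.* Put
$$Y_1=\ell^{-1/2}(S_th-h_0)+\Theta_1\zeta,\qquad Y_2=\ell^{5/2}B\partial S_th-\Theta_2\zeta .$$
Let $L=\delta\ell^{-1/2}$ and $\psi(y)=|y|\min(|y|,L)$. Define
$$R_t^2=\|\psi(Y_1^\sharp)\|^2+\|\psi(Y_2)\|^2 .$$
By (13), $\nabla\log g=\ell^{-5/2}Y_2$. By (11), $|\tilde a-a_0|\le C\ell^{1/2}\min(Y_1^\sharp,L)$. Since $\min(|y|,L)\,|z|\le\max(\psi(y),\psi(z))$, we obtain
$$\|(\tilde a-a_0)\nabla\log g\|^2\le CR_t^2/t.\tag{17}$$

The function $\psi$ is $2L$-Lipschitz. By Lemma 7(a), $R_t$ is therefore Lipschitz in $\zeta$ with constant $CL\ell^{1/2}=C\delta$.

The $L^\infty$ bounds in Lemma 7(a) say that the fields $\Theta_i\zeta$ have bounded pointwise variance. For $h=h_0$, (15) follows from this, from $\psi(y)\le y^2$, and from Lemma 7(c). By Lemma 7(b), replacing $h_0$ by $h$ changes $R_t$ by at most $CL\ell^{-1/2}\|h-h_0\|\le C\ell^{-1}\|h-h_0\|$. This proves (15).

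All terms of (16) are nonnegative and increasing in $\theta$, so we may assume $\theta\in C_c(0,\infty)$. Put $g_\varepsilon=g+\varepsilon$ and $u_\varepsilon=(f+\varepsilon)/g_\varepsilon$. Both $\Phi'(u_\varepsilon)$ and $\Phi(u_\varepsilon)-u_\varepsilon\Phi'(u_\varepsilon)$ are bounded Lipschitz functions of $(f,g)$, so they lie in $\mathbb D$. Test the localized equation for $f$ with the first, and the frozen equation for $g$ with the second. Using $\nabla f=g_\varepsilon\nabla u_\varepsilon+u_\varepsilon\nabla g$, we get
$$\frac d{dt}\int g_\varepsilon\Phi(u_\varepsilon)\,d\gamma_N=-\int\theta(u_\varepsilon)\Big[g_\varepsilon\langle\tilde a\nabla u_\varepsilon,\nabla u_\varepsilon\rangle+u_\varepsilon\langle(\tilde a-a_0)\nabla g,\nabla u_\varepsilon\rangle\Big]d\gamma_N .$$
For small $\delta$ we have $\tilde a\ge\frac{15}{16}a_0$. By Young's inequality and (17), the right side is at most
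$$-\frac78\int\theta(u_\varepsilon)\|A^{1/2}Du_\varepsilon\|^2g_\varepsilon\,d\gamma_N+\frac Ct\int u_\varepsilon^2\,\theta(u_\varepsilon)R_t^2\,g\,d\gamma_N .$$
Integrate in time and let $\varepsilon\to0$. Use Fatou's lemma for the dissipation and dominated convergence for the other terms. ∎

**Lemma 9.** *One can fix $\delta=\delta(K,m,\hat M)$ so that, for all $h\in X_N$ and $0<s\le t\le1$, the measure $\nu=\gamma_s^h\tilde P_{t-s}$ satisfies*
$$\operatorname{Ent}(\nu|\gamma_t^h)\le C\big(1+t^{-1/2}\|h-h_0\|^2\big),\tag{18}$$
$$\operatorname{Ent}(\nu|\gamma_N)\le C\big(t^{-1/4}+t^{-1/2}\|h-h_0\|^2\big).\tag{19}$$

*Proof.* Let $H(t)$ be the left side of (18), so that $H(s)=0$. It is finite and continuous, because $f_t$ and $\log g_t^h$ are continuous in $L^2(\gamma_N)$.

Apply (16) with $\theta(y)=1/y$. By (14), the dissipation is at least $\frac78H/t$. The error term is $\frac Ct\int R_t^2\,d\nu$, which we estimate by (4) and (15). We obtain, in integrated form,
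$$tH'\le-\big(\tfrac78-C\delta^2\big)H+C\big(1+t^{-1/2}\|h-h_0\|^2\big).$$
Fix $\delta$ with $C\delta^2\le1/8$. Integrating $(t^{3/4}H)'$ gives (18).

Next, $\operatorname{Ent}(\nu|\gamma_N)=H+\int\log g\,d\nu$. By (12) and (3), this is at most $2H-\frac12\log\det\Gamma_t+\|\partial S_th\|^2$. Lemma 7 gives (19). ∎

Both semigroups are strongly continuous on $L^1(\gamma_N)$. So for every probability measure $\nu\ll\gamma_N$,
$$\nu\tilde P_t=\lim_{s\downarrow0}\int\gamma_s^h\tilde P_{t-s}\ \nu(dh)\quad\text{in total variation}.\tag{20}$$

### 5.3 Nash's argument

Let $N=\infty$. An *entrance law* is a family of probability measures $\nu_t\ll\gamma$, $t>0$, such that $\nu_t=\nu_s\tilde P_{t-s}$ for $s<t$ and $\nu_t\to\delta_{h_0}$ weakly as $t\to0$. We write $\|\cdot\|_{TV}$ for the $L^1$ norm of densities.

**Proposition 10.** *There is at most one entrance law.*

*Proof. Step 1. An entrance law charges a fixed part of $\gamma_t$.* Fix $t\le1$ and a Borel set $S$. By Lemma 7(b) and the Cameron–Martin formula, $\gamma_t^h(S)\to\gamma_t(S)$ as $h\to h_0$. So (3) and (18) give
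$$\limsup_{h\to h_0}\ \sup_{s\le t}\ \gamma_s^h\tilde P_{t-s}(S)\le\frac C{\log(1/\gamma_t(S))}.$$
Apply (20) to $\nu_r$ and let $r\to0$. Since $\nu_r\tilde P_t=\nu_t\tilde P_r\to\nu_t$, the same bound holds for $\nu_t(S)$.

Let $u_t=d\nu_t/d\gamma_t$ and $S=\{u_t\ge1/2\}$. Then $\nu_t(S)\ge1/2$, and hence
$$\gamma_t(u_t\ge1/2)\ge c_0>0,\tag{21}$$
with $c_0$ independent of $t$ and of the entrance law.

*Step 2. Any two entrance laws overlap.* For $\varepsilon>0$, use (16) with $h=h_0$ and $\theta(y)=(y+\varepsilon)^{-2}\mathbf 1_{y<1}$. Then $u^2\theta(u)\le1$ and $0\le\Phi\le\log(1+1/\varepsilon)$. The dissipation is that of the bounded function $v_t=\log(u_t\wedge1+\varepsilon)$. By (14) and (15),
$$\int_s^1\operatorname{Var}_{\gamma_t}(v_t)\,\frac{dt}t\le C\log(1+1/\varepsilon)+C\log(1/s).$$
This holds first when the density at time $s$ is in $L^2$, and then in general by approximation in $L^1$.

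Let $\nu,\nu'$ be two entrance laws. Add their inequalities and let $s\to0$. We find a constant $C_1$, *independent of $\varepsilon$*, and arbitrarily small times $t$ at which both $v_t$ and $v_t'$ have variance at most $C_1$.

At such a time, (21) and Chebyshev's inequality give $\int v_t\,d\gamma_t\ge-\log2-\sqrt{C_1/c_0}$. A second use of Chebyshev's inequality gives
$$\gamma_t(u_t+\varepsilon\ge2\varepsilon_0)\ge\tfrac34,\qquad\varepsilon_0:=\tfrac14\exp\big(-\sqrt{C_1/c_0}-2\sqrt{C_1}\big).$$
The same holds for $u_t'$. Choose $\varepsilon=\varepsilon_0$. Then $u_t\wedge u_t'\ge\varepsilon_0$ on a set of $\gamma_t$-measure at least $1/2$. The distance $\|\nu_t-\nu_t'\|_{TV}$ is nonincreasing in $t$, so
$$d:=\lim_{t\downarrow0}\|\nu_t-\nu_t'\|_{TV}\le2-\varepsilon_0.\tag{22}$$

*Step 3. Conclusion.* Suppose $d>0$. As $s\downarrow0$, the measures $(\nu_s-\nu_s')^\pm\tilde P_{t-s}$ increase to measures $\nu_t^\pm$ of mass $d/2$. These satisfy
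$$\nu_t^\pm=\nu_s^\pm\tilde P_{t-s},\qquad\nu_t^+\le\nu_t,\qquad\nu_t^-\le\nu_t',\qquad\nu_t^+-\nu_t^-=\nu_t-\nu_t' .$$
So $\frac2d\nu^+$ and $\frac2d\nu^-$ are entrance laws whose distance tends to $2$ as $t\to0$. This contradicts (22). Hence $d=0$ and $\nu=\nu'$. ∎

### 5.4 Continuity at time zero

**Lemma 11.** *Start the localized diffusion at time $s$ from $\gamma_s$. Then for $s\le t\le1/2$,*
$$\mathbb E\sup_{s\le r\le t}\|h_r-h_0\|_\infty^2\le Ct^{1/50}.$$

*Proof.* By summation over dyadic intervals, it suffices to bound the supremum over $[t,2t]$. Let $t=\ell^4$ and $r\in[t,2t]$.

By Lemma 7(a), the increments of the field $J\Gamma_r^{1/2}\zeta$ have variance at most $C\min(\ell,|x-y|)\le C\ell^{3/4}|x-y|^{1/4}$. So its sup norm has second moment at most $C\ell^{3/4}$. This sup norm is $C\ell^{1/2}$-Lipschitz in $\zeta$. By (4) and (18),
$$\mathbb E\|h_r-S_rh_0\|_\infty^2\le C\ell^{3/4}.$$

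By (19), the law of the path after time $t$ has entropy at most $C/\ell$ relative to the stationary process. So (3) and (6), with $\beta=3/25$, give
$$\mathbb E\|h\|^2_{C^\beta([t,2t];C(\mathbb T))}\le C/\ell .$$

Take a grid in $[t,2t]$ of spacing $\ell^{9/2}$. It has at most $C\ell^{-1/2}$ points. With Lemma 7(c) we obtain
$$\mathbb E\sup_{[t,2t]}\|h_r-h_0\|_\infty^2\le C\big(\ell^{1/2}+\ell^{-1/2}\ell^{3/4}+\ell^{9\beta-1}\big)\le C\ell^{2/25}=Ct^{1/50}.\qquad∎$$

We now transfer these bounds to the true dynamics.

If $N<\infty$, the localized SDE has smooth coefficients of linear growth, so its law depends continuously on the initial law. Letting $s\to0$ shows that Lemma 11 and (19) hold for the localized process started at $h_0$. In this case let $\mathbb P$ be the law of the scheme started at $h_0$, and put $s=0$.

If $N=\infty$, take $s>0$ so small that $\gamma_s(\mathcal B)\ge1/2$. Let $\mathbb P=\mathbb P^s$ be the law of the true diffusion started at time $s$ from $\gamma_s(\cdot\,|\mathcal B)$ and held constant on $[0,s]$.

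In both cases let $f_t$ be the density of $h_t$ under $\mathbb P$. The true and localized processes agree until $\tau$. Hence, for $t\le1/2$, $\eta\le\delta/4$ and $\lambda\ge2$,
$$\mathbb P\Big(\sup_{r\le t}\|h_r-h_0\|_\infty>\eta\Big)\le C\eta^{-2}t^{1/50},\tag{23}$$
$$\int(f_t-\lambda)^+\,d\gamma_N\le Ct^{1/50}+\frac{Ct^{-1/4}}{\log\lambda}\qquad(t>s).\tag{24}$$
In (24), the first term bounds $\mathbb P(\tau\le t)$ and the second comes from (19).

## 6. Proofs of Theorems A, B and C

**Compactness.** Let $N_n\to\infty$, with $N_n=\infty$ allowed. Let $h^n\in X_{N_n}$ be $K$-admissible and converge uniformly to $h_0$, and let $s_n\to0$. Suppose that the laws $\mathbb P^n$ follow the true dynamics after time $s_n$, and satisfy (23) and (24) with $h^n,s_n$ in place of $h_0,s$.

*Claim. A subsequence converges weakly to a solution with datum $h_0$. This solution satisfies (23) and (24) with $s=0$, and the densities $f_t^n$ converge weakly in $L^1(\gamma)$ for each $t>0$.*

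The integral $\int(f^n_t-\lambda)^+$ is nonincreasing in $t$. Apply (24) at a time $r<t$, let $\lambda\to\infty$, and then let $r\to0$. This shows that $(f^n_t)_n$ is uniformly integrable for each $t>0$.

By (5), the laws are then tight on each interval $[t,\infty)$. By (23) they are tight on $[0,\infty)$. Take a convergent subsequence. Every weak $L^1$ limit point of $f_t^n$ is the density of $h_t$ under the limit law, so $f^n_t$ converges weakly. Corollary 6 shows that the limit law is a solution. The bounds (23) and (24) pass to the limit by lower semicontinuity. This proves the claim.

**Theorem A(1).** Existence follows from the claim, applied to $\mathbb P^s$ with $s\to0$.

For uniqueness, let $\mathbb P$ be any solution, with marginals $\nu_t$. Put $\kappa_t=\mathbb P(h_t\in\cdot\,,\ \tau>t)$. The killed processes agree, so $\kappa_t\le\kappa_s\tilde P_{t-s}$ for $s<t$. By continuity of paths, $\mathbb P(\tau>s)\to1$ as $s\to0$. Therefore $\kappa_s\tilde P_{t-s}$ increases, as $s\downarrow0$, to a probability measure $\tilde\nu_t\ge\kappa_t$, and
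$$\|\nu_t-\tilde\nu_t\|_{TV}\le2\,\mathbb P(\tau\le t)\to0\qquad(t\to0).$$
So $\tilde\nu$ is an entrance law. By Proposition 10 it does not depend on $\mathbb P$.

It follows that the marginals of any two solutions satisfy $\|\nu_t-\nu_t'\|_{TV}\to0$ as $t\to0$. This distance is nonincreasing in $t$, so it vanishes identically. The marginals determine the solution.

**Theorem A(2) and Theorem B.** Apply the claim to $\mathbb P_{h^n}$, or to the schemes, and use uniqueness. The statement about the stationary scheme is a case of Corollary 6.

**Theorem A(3).** Let $\mathbb Q_h$ be the laws of the diffusion of $(\mathcal E,\mathcal D)$, defined for $\mu$-a.e. $h$. By uniqueness, it suffices to show that for a.e. $h$ all marginals of $\mathbb Q_h$ at positive times are absolutely continuous.

Fix $h_0\in\mathcal X$ with its ball $\mathcal B$, and let $t\le1$. By (3), (19) and (20), every probability measure $\nu\ll\gamma$ carried by $\mathcal B$ satisfies
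$$\mathbb Q_\nu(h_t\in S,\ \tau>t)\le\nu\tilde P_t(S)\le\frac{Ct^{-1/2}}{\log(1/\gamma(S))}.$$
So for a.e. $h\in\mathcal B$ the same bound holds for $\mathbb Q_h$, for all rational $t\le1$ and all $S$ in a countable generating algebra. Hence $\mathbb Q_h(h_t\in\cdot\,,\tau>t)\ll\gamma$ for these $t$.

If $h$ is interior to $\mathcal B$, then $\mathbb Q_h(\tau>t)\to1$ as $t\to0$. The dynamics preserves absolute continuity, so all marginals of $\mathbb Q_h$ at positive times are absolutely continuous. The interiors of countably many such balls cover $\mathcal X$, which completes the proof.

**Theorem A(4).** Apply (9) to the density of $h_1$.

**Theorem C.** If $m\ge7$, Proposition 4 shows that $\mathbb Q_\mu$-a.s. the process never hits $\partial U$. If $m<7$, it hits $\partial U$ in some bounded time interval with positive probability. By ergodicity it then does so at arbitrarily large times, almost surely.

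Under $\mathbb P_{h_0}$, the law of $(h_{s+t})_{t\ge0}$ is absolutely continuous with respect to $\mathbb Q_\mu$ for every $s>0$. Both statements therefore transfer to $\mathbb P_{h_0}$. ∎

## 7. Proof of Theorem D

Let $F=\langle h,\varphi\rangle$ and $b_\varepsilon(h)=\langle M(h^\varepsilon)\partial^3h^\varepsilon,\varphi'\rangle$. We first work under $\mathbb Q_\mu$.

Each $G\in\mathcal D$ has a Fukushima decomposition $G(h_t)-G(h_0)=\mathcal M_t^G+\mathcal N_t^G$. Here $\mathcal M^G$ is a continuous martingale with bracket $2\int_0^t\int M|\nabla G|^2$, and $\mathbb E|\mathcal N^G_t|^2\le Ct\,\mathcal E(G)$. If $G$ is in the domain of the generator $\mathcal L$, then $\mathcal N^G_t=\int_0^t\mathcal LG(h_r)\,dr$ [CF]. We show that
$$\int_0^tb_\varepsilon(h_r)\,dr\to\mathcal N_t^F\quad\text{in }L^1(\mathbb Q_\mu).\tag{25}$$

*Step 1. Integration by parts.* Since $m>2$, we can choose $0<\kappa<\alpha<1/2$ with $\kappa(m+3)+\alpha>3$. Let $M_\varepsilon(y)=y^m\theta(y/\varepsilon^\kappa)$, where $\theta$ is smooth and monotone, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
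$$V=\rho_\varepsilon*\big(M_\varepsilon(h^\varepsilon)\varphi'\big),\qquad\tilde b=\langle M_\varepsilon(h^\varepsilon)\partial^3h^\varepsilon,\varphi'\rangle .$$
The Gaussian divergence of the vector field $BV$ is $\langle\partial h,BV\rangle-\operatorname{Tr}D(BV)$. The first term equals $-\tilde b$. The trace is
$$\int M_\varepsilon'(h^\varepsilon)\varphi'\,dx\ \sum_{k\ne0}\frac{(2\pi k)^2\,\hat\rho_\varepsilon(k)^2}{2\pi ik}=0,$$
because the summand is odd in $k$.

Let $\eta=\varepsilon^8$, $\chi=1-e_\eta$ and $b^*=\chi\tilde b+\langle V,\nabla\chi\rangle$. Then $b^*\in L^2(\gamma)$, and $\chi$ and $b^*$ vanish outside $U$. Gaussian integration by parts against $\chi G$ gives
$$\int_Ub^*G\,d\gamma=-\int_U\langle\chi V,\nabla G\rangle\,d\gamma,\qquad G\in\mathcal C.\tag{26}$$

*Step 2. Error bounds.* We claim that, as $\varepsilon\to0$,
$$\int_U|b^*-b_\varepsilon|\,d\gamma\to0,\qquad\int_U\int_{\mathbb T}\frac{|\chi V-M(h)\varphi'|^2}{M(h)}\,dx\,d\gamma\to0.\tag{27}$$
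Let $\Omega_\varepsilon$ be the event that $|h(x)-h(y)|\le\varepsilon^\alpha$ whenever $|x-y|\le4\varepsilon$. Its complement has measure $O(\varepsilon^p)$ for every $p$. Both integrands over $U$ in (27) have $L^2(\gamma)$ norm bounded by a power of $1/\varepsilon$. This follows from Lemma 2(a) and from $h\ge\eta$ where $\chi\ne0$. So we may restrict to $\Omega_\varepsilon\cap U$.

On this set $|\partial^3h^\varepsilon|\le C\varepsilon^{\alpha-3}$, and $M_\varepsilon(h^\varepsilon)\ne M(h^\varepsilon)$ only where $h\le3\varepsilon^\kappa$. By (7), the contribution of $|b_\varepsilon-\tilde b|$ is at most $C\varepsilon^{\kappa(m+3)+\alpha-3}\to0$. By (7) and Cauchy–Schwarz, that of $|(1-\chi)\tilde b|$ is at most $C\varepsilon^{-3}\eta^{1/2}=C\varepsilon$.

For small $\varepsilon$, on $\Omega_\varepsilon\cap U$,
$$V(x)\ne0\quad\Longrightarrow\quad h(x)\ge\varepsilon^\kappa/2\ \text{ and }\ |V(x)|\le CM(h(x)).$$
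By Lemma 2(b), $h\le3\eta+\varepsilon^\alpha<\varepsilon^\kappa/2$ on the support of $\nabla\chi$. Hence $\langle V,\nabla\chi\rangle=0$, which proves the first limit in (27).

For the second limit, the integrand is at most $CM(h)$ on $\Omega_\varepsilon\cap U$, and it tends to $0$ pointwise. Dominated convergence applies.

*Step 3. Conclusion.* Let $v=(1-\mathcal L)^{-1}(F-b^*)$. By (26),
$$\mathcal E_1(v-F,G)=\int_U\langle\chi V-M(h)\varphi',\nabla G\rangle\,d\gamma,\qquad G\in\mathcal C .$$
By (27) and Proposition 3, $v\to F$ in $\mathcal D$. Therefore
$$\int_0^t(v-F+b^*)(h_r)\,dr=\mathcal N_t^v\to\mathcal N_t^F\quad\text{in }L^2(\mathbb Q_\mu).$$
Together with the first limit in (27), this proves (25).

Under $\mathbb P_{h_0}$, the law of the path after time $s>0$ has a density with respect to $\mathbb Q_\mu$ that depends only on $h_s$. So the limit in Theorem D exists in probability. Subtracting it from $\langle h_t-h_s,\varphi\rangle$ leaves continuous local martingales, linear in $\varphi$, with brackets $2\int_s^t\int M(h_r)|\varphi'|^2dx\,dr$. They extend to $s=0$, because the brackets stay bounded as $s\to0$. The martingale representation theorem [DZ, Theorem 8.2], applied in $H^{-2}(\mathbb T)$ after localization, provides $W$. ∎
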